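\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmpl}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Linkage of Pfister Forms and the $u$-Invariant\\ of Finitely Generated Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a finitely generated field $F$ of transcendence degree $d$ over a totally imaginary number field, we prove that any $r$ quadratic forms over $F$ in more than $2^{d+2}r$ variables have a common zero over an extension of odd degree. We conclude that $u(F)=2^{d+2}$, that any three $(d+2)$-fold Pfister forms over $F$ share a $(d+1)$-fold factor, and that every nonreal finitely generated field has finite $u$-invariant. We also prove the Hasse principle for smooth complete intersections of $r$ quadrics in at least $4r+1$ variables over any number field.
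\end{abstract}

\section{Introduction}

Computing the $u$-invariant is one of the oldest problems about quadratic forms over fields. For a nonreal field $F$, the invariant $u(F)$ is the supremum of the dimensions of the anisotropic forms over $F$. It is closely tied to linkage. Pfister forms are called $m$-linked if some $m$-fold Pfister form divides all of them, and such a divisor is found by making auxiliary forms isotropic.

Let $F$ be a finitely generated extension of transcendence degree $d$ of a field $k$. The following is known:
\begin{itemize}
\item If $k$ is finite, then $u(F)=2^{d+1}$, by Tsen--Lang theory.
\item If $k$ is a $p$-adic field, then $u(F)=2^{d+2}$. For $d=1$ and $p$ odd this is due to Parimala and Suresh \cite{PS} (see also \cite{HHK}). Leep \cite{Leep:2013} deduced the general case from a theorem of Heath-Brown \cite{HB}.
\item If $k$ is a totally imaginary number field and $d=0$, then $u(F)=4$, by the Hasse--Minkowski theorem. For $d=1$, Lieblich, Parimala and Suresh \cite{LPS} showed that a conjecture of Colliot-Th\'el\`ene on zero-cycles implies $u(F)<\infty$, and Suresh \cite{Suresh} proved that every class in $H^3(F,\Z/2\Z)$ is a symbol.
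\end{itemize}
Over number fields we know of no published unconditional proof that $u(F)$ is finite for any $d\geq 1$.

\begin{ques}\label{Qu}
Is the $u$-invariant of every nonreal finitely generated field finite? Is it $2^{d+2}$ in transcendence degree $d$ over a totally imaginary number field?
\end{ques}

\begin{ques}\label{Qlink}
In the latter case, are any two $(d+2)$-fold Pfister forms $(d+1)$-linked?
\end{ques}

In Section \ref{SectionLink} we show that all of this is true. The plan loosely resembles the work of Chapman and Dolphin \cite[Section 4]{CD}. They force linkage one slot at a time, by making auxiliary forms isotropic along a tower of extensions over which the given Pfister forms stay anisotropic. Their tower is built from function fields of quadrics, so the linkage obtained at the top does not descend. We use a tower of constant extensions of odd degree, as Leep did over $p$-adic fields, and then the isotropy that we need does descend. The price is that isotropy at the top of the tower is no longer automatic. Proving it takes up most of this paper, and has no counterpart in \cite{CD}.

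What has to be shown is that $r$ arbitrary quadratic forms in $4r+1$ variables over a totally imaginary number field acquire a common zero somewhere in the tower (Theorem \ref{global} and Lemma \ref{tower}). A bound linear in $r$ is essential. The bounds of Birch \cite{Birch} and Leep \cite{Leep:1984} are quadratic in $r$. Rydin Myerson \cite{RM} proved the Hasse principle over $\Q$ for smooth systems in at least $9r$ variables, but the systems that come from function fields are very singular. Even for smooth systems, the following question arises.

\begin{ques}\label{QHasse}
Does the Hasse principle hold for smooth complete intersections of $r$ quadrics in at least $4r+1$ variables?
\end{ques}

For $r=2$ this was proved in \cite{CTSSD}. We prove it for all $r$ in Section \ref{SectionGlobal}.

The argument has three steps. In Section \ref{SectionStable} we reduce to systems that satisfy a stability condition. In Section \ref{SectionLocal} we adapt Heath-Brown's method to find nonsingular local zeros of such systems. In Section \ref{SectionGlobal} we pass from local to global zeros by the circle method. The minor arcs are handled by a mean value estimate on the space of lattices, which extends to systems the approach of Buterus, G\"otze, Hille and Margulis \cite{BGHM} to a single form. The main new ingredient is Lemma \ref{onestep}, which converts stability into a contraction inequality with the sharp exponent.

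\section{Preliminaries}

\subsection{Quadratic Forms}

Our references are \cite{EKM} and \cite{Lam}. Apart from finite fields, and unless stated otherwise, fields have characteristic $0$. The polar form of a quadratic form $q$ is $B_q(x,y)=q(x+y)-q(x)-q(y)$.

A \emph{system} over a field $k$ is a linearly independent family $q_1,\dots,q_r$ of quadratic forms on $V=k^n$, with $r\geq1$. We write $W$ for its span, and for a subspace $U\subseteq V$ we put
$$W_U=\{q\in W : q|_U=0\}.$$
A \emph{zero} is a nonzero vector $x$ at which all the $q_i$ vanish. It is \emph{nonsingular} if the linear forms $B_{q_i}(x,\cdot)$ are linearly independent.

An $m$-fold Pfister form is a form $\langle 1,a_1\rangle\otimes\dots\otimes\langle 1,a_m\rangle$. We use four standard facts about forms over a field $F$.
\begin{enumerate}
\item[(Q1)] An anisotropic form stays anisotropic over every extension of odd degree (Springer; see \cite[Chapter VII]{Lam}).
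\item[(Q2)] Two forms $q_1,q_2$ have a common zero over $F$ if and only if $q_1+tq_2$ is isotropic over $F(t)$ (Amer, and Brumer \cite{Brumer}).
\item[(Q3)] Let $\rho$ be a Pfister factor of a Pfister form $\varphi$, and write $\varphi\cong\rho\perp\varphi'$. If $\varphi'$ represents $a\in F^\times$, then $\rho\otimes\langle1,a\rangle$ is a factor of $\varphi$ \cite[Chapter X, \S1]{Lam}.
\item[(Q4)] Every anisotropic form is isometric to $\varphi_0\perp\langle1,1\rangle\otimes\psi$ for some forms $\varphi_0$ and $\psi$, with $\varphi_0$ anisotropic over $F(\sqrt{-1})$ \cite[Chapter VII, \S3]{Lam}.
\end{enumerate}

\subsection{Lattices}

Real and complex matrices carry the Hilbert--Schmidt norm, and exterior powers carry the induced norms. For a discrete subgroup $\Gamma\subset\R^N$ with basis $z_1,\dots,z_j$ put $|\Gamma|=\|z_1\wedge\dots\wedge z_j\|$, with $|0|=1$. For a lattice $\Lambda\subset\R^N$ of covolume $1$, let $H_j(\Lambda)$ be the maximum of $|\Gamma|^{-1}$ over the subgroups $\Gamma\subseteq\Lambda$ of rank $j$, and let
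$$H(\Lambda)=\max_{0\leq j\leq N}H_j(\Lambda).$$
Let $\lambda_1\leq\dots\leq\lambda_N$ be the successive minima of $\Lambda$. With constants depending only on $N$, we have:
\begin{enumerate}
\item[(L1)] $H_j(\Lambda)\asymp(\lambda_1\cdots\lambda_j)^{-1}\asymp\lambda_{j+1}\cdots\lambda_N$.
\item[(L2)] For $t\geq1$, the number of $z\in\Lambda$ with $\|z\|\leq t$ is $\ll\prod_i(1+t/\lambda_i)\ll t^NH(\Lambda)$.
\item[(L3)] If $\Gamma,\Gamma'\subseteq\Lambda$ are primitive and $\Gamma''$ is the smallest primitive subgroup containing both, then $|\Gamma\cap\Gamma'|\,|\Gamma''|\leq|\Gamma|\,|\Gamma'|$.
\end{enumerate}
The first two are standard consequences of Minkowski's theory \cite{Cassels}. The third is \cite[Lemma 5.6]{EMM}.

\subsection{Rational Maps and Orbits}

Let $f=(f_1,\dots,f_N)$ consist of rational functions in $r$ variables, with numerators and denominators of degree at most $D$. We only evaluate $f$ where the denominators are nonzero. If $N=r$, then by B\'ezout's theorem each fibre of $f$ has $O(1)$ points with nonzero Jacobian determinant. We need two consequences for arbitrary $N$. The constants depend only on $r$, $N$ and $D$.
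\begin{enumerate}
\item[(B1)] Over a field $\F$ with $Q$ elements, and for $\delta\geq0$, there are $O(Q^\delta)$ points of $\F^r$ at which $f=0$ and $\dim\ker df\leq\delta$.
\item[(B2)] Over $\R$, if $f$ maps $[-1,1]^r$ into $[-1,1]^N$, then
$$\int_{[-1,1]^r}\|\partial_1f\wedge\dots\wedge\partial_rf\|\,d\alpha=O(1).$$
\end{enumerate}
For (B1) we may take $\delta<r$ to be an integer. At each such point some minor of $df$ of size $r-\delta$ is nonzero. Fixing the minor and the remaining $\delta$ coordinates leaves $O(1)$ points. For (B2), bound the integrand by the sum of the absolute values of the $r\times r$ minors of $df$, and apply the change of variables formula to each of them.

We also use the rational form of the Hilbert--Mumford criterion.

\begin{thm}[{Kempf \cite[Section 4]{Kempf}}]\label{kempf}
Let $k$ be a perfect field, $Z$ an algebraic representation of $\GL_n$ over $k$, $z\in Z(k)$, and $S\subseteq Z$ a closed invariant subvariety defined over $k$. If the Zariski closure of the orbit of $z$ meets $S$, then there is a one-parameter subgroup $\lambda$ of $\GL_n$, defined over $k$, such that the image of $z$ under $\lambda(t)$ has a limit in $S$ as $t\to0$.
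\end{thm}

\section{Stable Systems of Quadratic Forms}\label{SectionStable}

In this section, $E$ is $\R$, $\C$ or a $p$-adic field. For a system over $E$ and $g\in\Mat_n(E)$ put
$$J(g)=\|(q_1\circ g)\wedge\dots\wedge(q_r\circ g)\|,$$
using any norm on the $r$th exterior power of the space of quadratic forms. Let $\theta>0$ be rational. We call the system \emph{$\theta$-stable} over $E$ if
$$J(g)\gg|\det g|^{2\theta}$$
as $g$ runs over any given bounded subset of $\Mat_n(E)$. This does not depend on the norm, or on the bases of $V$ and $W$. The notion, and the way Kempf's theorem is applied to it below, are close to Derksen's $G$-stable rank \cite{Derksen}.

\begin{lem}\label{minimal}
Suppose that $r$ quadratic forms on $k^{4r+1}$ have no common zero over the field $k$. Then there are a subspace $V\subseteq k^{4r+1}$ and a rational number $0<\theta<\frac14$ such that the span $W$ of the restrictions of these forms to $V$ is nonzero and satisfies
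\begin{equation}\label{subspace}
\dim W_U\leq\theta\codim_VU\quad\text{for all $k$-subspaces } U\subseteq V.
\end{equation}
\end{lem}

\begin{proof}
For a subspace $U$ let $r(U)$ be the dimension of the span of the restrictions to $U$. Choose $V$ of minimal dimension $n$ subject to $\dim V>4r(V)$. Then $V\neq0$, and $W\neq0$ because there is no common zero. In particular $n\geq5$. If $U\subset V$ has codimension $c\geq1$, then $\dim U\leq4r(U)$, so
$$4\dim W_U=4r(V)-4r(U)\leq c-1\leq c\,(1-1/n).$$
Take $\theta=(n-1)/4n$.
\end{proof}

\begin{prop}\label{stable}
A system over a number field $k$ which satisfies \eqref{subspace} is $\theta$-stable over $E$ for every embedding $k\to E$.
\end{prop}

\begin{proof}
Write $2\theta=b/a$ with positive integers $a$ and $b$. Let $\mathcal Q$ be the space of quadratic forms in $n$ variables, and let $\omega=q_1\wedge\dots\wedge q_r$. The group $\GL_n$ acts on the right on $Z=(\bigwedge^r\mathcal Q)^{\otimes a}\oplus\Mat_n$ by
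$$(\tau,A)\cdot g=\bigl((\det g)^{-b}\,\tau\circ g,\ Ag\bigr).$$
Put $z=(\omega^{\otimes a},1)$ and $S=0\oplus\Mat_n$.

Suppose that the system is not $\theta$-stable over $E$. Then there is a bounded sequence $g_\nu\in\GL_n(E)$ with $J(g_\nu)^a|\det g_\nu|^{-b}\to0$. A subsequence of $z\cdot g_\nu$ converges to a point of $S(E)$, so the Zariski closure of the orbit of $z$ meets $S$. Let $\lambda$ be given by Theorem \ref{kempf}. There is a $k$-basis $e_1,\dots,e_n$ of $V$ with $\lambda(t)e_i=t^{\mu_i}e_i$. The second component of $z\cdot\lambda(t)$ has a limit, so $\mu_i\geq0$ for all $i$. The first component tends to $0$, so
\begin{equation}\label{order}
\operatorname{ord}_{t=0}\bigl(\omega\circ\lambda(t)\bigr)>2\theta\sum_i\mu_i.
\end{equation}

For real $s\geq0$ let $W^s$ be the space of $q\in W$ such that $q\circ\lambda(t)$ has order greater than $s$. In a basis of $W$ adapted to this filtration, the lowest order terms of the basis vectors are linearly independent. Hence the left side of \eqref{order} is the sum of the orders of these basis vectors, which is $\int_0^\infty\dim W^s\,ds$. Every form in $W^s$ vanishes on the span of the $e_i$ with $2\mu_i\leq s$. By \eqref{subspace},
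$$\int_0^\infty\dim W^s\,ds\leq\theta\int_0^\infty\#\{i:2\mu_i>s\}\,ds=2\theta\sum_i\mu_i,$$
which contradicts \eqref{order}.
\end{proof}

Over $\R$ and $\C$ we write $q_i(x)=\frac12x^TM_ix$ with $M_i$ symmetric, and we put
$$J(g,h)=\|g^TM_1h\wedge\dots\wedge g^TM_rh\|.$$
We may take $J(g)=J(g,g)$. The number $J(g,h)$ is unchanged when $g$ or $h$ is multiplied on the right by a unitary matrix.

\begin{lem}\label{twosided}
If a system is $\theta$-stable over $\R$, then $J(g,h)\gg|\det g\det h|^\theta$ for $g$ and $h$ in any given bounded subset of $\Mat_n(\R)$.
\end{lem}

\begin{proof}
We may assume that $g$ and $h$ are invertible. Write $h^{-1}g=O_2^{-1}D^2O_1$ with $O_1,O_2$ orthogonal and $D$ positive diagonal. Put $f=gO_1^{-1}D^{-1}$. Then $g=fDO_1$ and $h=fD^{-1}O_2$. We have $|\det f|^2=|\det g\det h|$, and $f$ is bounded because $ff^T=(fD)(fD^{-1})^T$ is.

Let $\xi=f^TM_1f\wedge\dots\wedge f^TM_rf$. Let $\mathcal D$ be the self-adjoint operator on $\bigwedge^r\Mat_n(\R)$ induced by $A\mapsto DAD^{-1}$. Then $J(g,h)=\|\mathcal D\xi\|$. Transposition is an isometry and fixes each $f^TM_if$, so also $J(g,h)=\|\mathcal D^{-1}\xi\|$. Therefore
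$$J(f)^2=\langle\mathcal D\xi,\mathcal D^{-1}\xi\rangle\leq J(g,h)^2,$$
and the claim follows from $J(f)\gg|\det f|^{2\theta}$.
\end{proof}

\begin{lem}\label{sum}
Let $q_1(x),\dots,q_r(x)$ and $q'_1(x'),\dots,q'_{r'}(x')$ be $\theta$-stable systems over $\C$ in disjoint sets of variables. Then the system of all $r+r'$ forms in the variables $(x,x')$ is $\theta$-stable over $\C$.
\end{lem}

\begin{proof}
After multiplying $g$ on the right by a unitary matrix, we may assume that $g(x,x')=(g_1x+g_3x',\,g_2x')$. Split the space of quadratic forms as $\mathcal Q_{xx}\oplus\mathcal Q_{xx'}\oplus\mathcal Q_{x'x'}$, according to the variables in each monomial. The form $q_i'\circ g=q_i'\circ g_2$ lies in $\mathcal Q_{x'x'}$, and the $\mathcal Q_{xx}$-component of $q_i\circ g$ is $q_i\circ g_1$. So the component of the full wedge product in $\bigwedge^r\mathcal Q_{xx}\otimes\bigwedge^{r'}\mathcal Q_{x'x'}$ is
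$$\Bigl(\bigwedge_i q_i\circ g_1\Bigr)\otimes\Bigl(\bigwedge_i q_i'\circ g_2\Bigr).$$
For bounded $g$ its norm is $\gg|\det g_1\det g_2|^{2\theta}=|\det g|^{2\theta}$.
\end{proof}

\begin{exmpl}\label{smooth}
Let $n>r$, and consider a system over $\C$ all of whose zeros are nonsingular. It is $(r/n)$-stable. Indeed, the $r$-tuples of forms with a singular zero form a hypersurface, defined by a homogeneous polynomial called the discriminant (see \cite{Benoist} or \cite[Chapter 13]{GKZ}). This polynomial is invariant under $\SL_n\times\SL_r$. For $g\in\SL_n(\C)$, some element of $\SL_r(\C)$ turns the $q_i\circ g$ into orthogonal vectors of length $J(g)^{1/r}$. Their discriminant is a nonzero number independent of $g$, so $J(g)\gg1$ on $\SL_n(\C)$. By homogeneity, $J(g)\gg|\det g|^{2r/n}$ for all $g$.
\end{exmpl}

\section{Stable Systems over $p$-adic Fields}\label{SectionLocal}

In this section we follow the method of Heath-Brown \cite{HB}, which is to choose a minimal model and count the points of its reduction. We give the details because we need a nonsingular zero of a system that may be singular.

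\begin{lem}\label{finite}
For each $n$ there is a number $Q_0(n)$ with the following property. Let $\F$ be a finite field, of any characteristic, with $Q\geq Q_0(n)$ elements. Consider a system on $V=\F^n$ such that
$$2\dim W_U<\codim U\quad\text{for all subspaces } U\neq V.$$
Then the system has a nonsingular zero over $\F$.
\end{lem}

\begin{proof}
All constants depend only on $n$. Fix a subspace $U\subseteq V$ of codimension $c$, together with a basis of $U$. For $q\in W$ let $U_q\subseteq U$ be the radical of $B_q|_U$, and let
$$T_q=\{q'\in W:B_{q'}\text{ vanishes on }U_q\times U_q\}.$$
Some subspace $U_1$ spanned by basis vectors is a complement of $U_q$ in $U$, and $B_q$ is nondegenerate on $U_1$. There are $O(1)$ possibilities for $U_1$. For any $q'\in W$ whose polar form is nondegenerate on $U_1$, let $\sigma(q')$ be the restriction of $q'$ to the orthogonal complement of $U_1$ in $U$, viewed as a form on $U/U_1$. Then $\sigma$ is a rational map of degree $O(1)$, and $\sigma(q)=q|_{U_q}$ has zero polar form. If $\varepsilon^2=0$, $x\in U_q$ and $y\in U$, then
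$$(q+\varepsilon q')(x+\varepsilon y)=q(x)+\varepsilon q'(x).$$
So the differential of $\sigma$ at $q$ is $q'\mapsto q'|_{U_q}$. We apply (B1) to $\sigma$ and to its polar form. For every $\delta\geq0$ this gives:
\begin{enumerate}
\item[(a)] there are $O(Q^\delta)$ forms $q\in W$ with $q|_{U_q}=0$ and $\dim W_{U_q}\leq\delta$;
\item[(b)] there are $O(Q^\delta)$ forms $q\in W$ with $\dim T_q\leq\delta$.
\end{enumerate}

Let $N(U)$ be the number of vectors in $U$ at which the system vanishes, and let $\chi$ be a nontrivial additive character of $\F$. Then
$$N(U)=Q^{-r}\sum_{q\in W}G(q),\qquad G(q)=\sum_{x\in U}\chi(q(x)),$$
and $|G(q)|^2=Q^{n-c}\sum_{x\in U_q}\chi(q(x))$. The map $q:U_q\to\F$ is additive, and it is either zero or surjective. (The second case occurs only in characteristic $2$.) Hence $G(q)=0$ unless $q|_{U_q}=0$, and in that case $|G(q)|=Q^{n-(c+c')/2}$, where $c'=\codim_VU_q$.

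Among these terms, $c'=0$ occurs only for $U=V$ and $q=0$. For $c'\geq1$ the hypothesis gives $\dim W_{U_q}\leq(c'-1)/2$, so by (a) there are $O(Q^{(c'-1)/2})$ terms. It follows that
\begin{equation}\label{count}
N(V)=Q^{n-r}+O(Q^{n-r-1/2}),\qquad N(U)=O(Q^{n-r-(c+1)/2})\quad\text{if } c\geq1.
\end{equation}

Now take $U=V$. A singular zero lies in $V_q$ for some nonzero $q\in W$, and therefore in
$$V'_q=\{x\in V_q:q'(x)=0\text{ for all }q'\in T_q\}.$$
This is a subspace, since the forms in $T_q$ are additive on $V_q$. Its codimension $c$ is positive, since $q\in T_q$. As $T_q\subseteq W_{V'_q}$, we have $\dim T_q\leq(c-1)/2$. By (b), each value of $c$ arises from $O(Q^{(c-1)/2})$ forms $q$. By \eqref{count}, there are thus $O(Q^{n-r-1})$ singular zeros in all. For large $Q$ this is less than $N(V)-1$.
\end{proof}

We may assume that $Q_0(n)$ increases with $n$.

\begin{prop}\label{local}
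Let $E$ be a $p$-adic field whose residue field has $Q\geq Q_0(n)$ elements. A system in $n$ variables which is $\theta$-stable over $E$ with $\theta<\frac14$ has a nonsingular zero over $E$.
\end{prop}

\begin{proof}
Let $\mathcal O$ be the valuation ring, and normalize the absolute value so that a uniformizer has absolute value $Q^{-1}$. Define $J$ by the maximum norm with respect to the basis given by monomials. On the invertible matrices over $E$ with entries in $\mathcal O$, the function $J(g)|\det g|^{-2\theta}$ is bounded away from $0$ and takes values in a discrete subgroup of $\R_{>0}$. So it attains its minimum at some $g_0$.

Replace each $q_i$ by $q_i\circ g_0$. Then replace these forms by an $\mathcal O$-basis of the module of all forms in their span with coefficients in $\mathcal O$. Now $J(1)=1$, so the reductions of the $q_i$ form a system over the residue field, with span $\overline W$ say. By minimality,
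$$J(g)\geq|\det g|^{2\theta}\quad\text{for all } g\in\Mat_n(\mathcal O).$$

Let $U$ be a subspace of codimension $c\geq1$ over the residue field, and let $l=\dim\overline W_U$. After a change of basis in $\GL_r(\mathcal O)$, the reductions of $q_1,\dots,q_l$ vanish on $U$. Choose $g$ so that $g\mathcal O^n$ is the preimage of $U$. Then $|\det g|=Q^{-c}$. The forms $q_1\circ g,\dots,q_l\circ g$ reduce to zero, so $J(g)\leq Q^{-l}$. Thus $l\leq2\theta c<c/2$. By Lemma \ref{finite} the reduced system has a nonsingular zero, and it lifts by Hensel's lemma.
\end{proof}

\section{Stable Systems over Number Fields}\label{SectionGlobal}

Up to and including Theorem \ref{asymptotic}, fix a system $q_i(x)=\frac12x^TM_ix$, $1\leq i\leq r$, with integer coefficients, which is $\theta$-stable over $\R$. Implied constants may depend on the system and on $\theta$. For $\alpha\in\R^r$ put $q_\alpha=\sum\alpha_iq_i$ and $M_\alpha=\sum\alpha_iM_i$. For $P\geq1$ define linear maps of $\R^n\oplus\R^n$ by
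$$a_P(x,y)=(P^{-1}x,Py),\qquad s_\alpha(x,y)=(x,y+M_\alpha x).$$
They have determinant $1$ and satisfy
\begin{equation}\label{commute}
a_Ps_\alpha=s_{P^2\alpha}\,a_P.
\end{equation}
The lattice $\Lambda_{P,\alpha}=a_Ps_\alpha\Z^{2n}$ depends on $\alpha$ only modulo $\Z^r$. Put $\kappa=2\theta n-2r$. Applying stability to small scalar matrices shows that $\kappa\geq0$.

The first lemma bounds an integral by the volume of an algebraic image. A similar use of geometric invariant theory appears in Gressman's work on affine curvature \cite{Gressman}.

\begin{lem}\label{onestep}
Uniformly for $P\geq1$ and for discrete subgroups $\Gamma\subset\R^{2n}$,
$$\int_{[-1,1]^r}|a_Ps_\alpha\Gamma|^{-2\theta}\,d\alpha\ll P^\kappa\,|\Gamma|^{-2\theta}.$$
\end{lem}

\begin{proof}
Let $j$ be the rank of $\Gamma$. The cases $j=0$ and $j=2n$ are clear since $\kappa\geq0$, so assume $0<j<2n$. Let $\Pi(\alpha)$ be the matrix of the orthogonal projection onto the span of $a_Ps_\alpha\Gamma$. We have $\Pi=A(A^TA)^{-1}A^T$ for a matrix $A$ whose entries are affine functions of $\alpha$. So $f(\alpha)=(\Pi(\alpha),\alpha)$ is a rational map of bounded degree, and on the cube its coordinates lie in $[-1,1]$. Put
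$$\varrho(\alpha)=|s_\alpha\Gamma|\,/\,|a_Ps_\alpha\Gamma|.$$
On the cube we have $|s_\alpha\Gamma|\asymp|\Gamma|$. By (B2) it is therefore enough to prove that
\begin{equation}\label{jacobian}
\|\partial_1f\wedge\dots\wedge\partial_rf\|\gg P^{-\kappa}\varrho^{2\theta}.
\end{equation}

Fix $\alpha$. Let the columns of $X=\binom{X_1}{X_2}$ be an orthonormal basis of the image of $\Pi(\alpha)$, and let those of $Y=\binom{Y_1}{Y_2}$ be an orthonormal basis of its kernel. Each block has $n$ rows. By \eqref{commute}, $\Pi(\alpha+t\beta)$ fixes the columns of $s_{tP^2\beta}X$. Differentiating at $t=0$ and multiplying by $Y^T$ gives
$$Y^T(\partial_\beta\Pi)X=P^2\,Y_2^TM_\beta X_1.$$
The $n\times n$ matrices $g_0=(Y_2Y_2^T)^{1/2}$ and $h_0=(X_1X_1^T)^{1/2}$ have eigenvalues in $[0,1]$, and $\|Y_2^TM_\beta X_1\|=\|g_0M_\beta h_0\|$. Put $g=g_0+P^{-2}I_n$ and $h=h_0+P^{-2}I_n$. Then for all $\beta\in\R^r$,
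$$P^2\|gM_\beta h\|\leq P^2\|g_0M_\beta h_0\|+3\|M_\beta\|\leq\|\partial_\beta\Pi\|+3\|M_\beta\|\ll\|\partial_\beta f\|.$$
Passing to $r$th exterior powers and using Lemma \ref{twosided}, we get
\begin{equation}\label{jac2}
\|\partial_1f\wedge\dots\wedge\partial_rf\|\gg P^{2r}J(g,h)\gg P^{2r}(\det g\det h)^\theta.
\end{equation}

The number $\varrho$ is the volume spanned by the columns of $a_P^{-1}X$. Since $X_2^TX_2\leq I_j$,
\begin{align*}
\varrho^2&=\det(P^2X_1^TX_1+P^{-2}X_2^TX_2)\leq P^{-2j}\det(I_j+P^4X_1^TX_1)\\
&=P^{-2j}\det(I_n+P^4h_0^2)\leq P^{4n-2j}(\det h)^2.
\end{align*}
The map $a_P$ is symmetric of determinant $1$, so the Hodge star intertwines $\bigwedge^ja_P^{-1}$ with $\bigwedge^{2n-j}a_P$. Hence $\varrho$ is also the volume spanned by the columns of $a_PY$. The same computation, with $Y_2$ and $2n-j$ in place of $X_1$ and $j$, gives $\varrho^2\leq P^{2j}(\det g)^2$. Thus $\det g\det h\geq P^{-2n}\varrho^2$. Together with \eqref{jac2}, this proves \eqref{jacobian}.
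\end{proof}

The passage from one subgroup to the maximum over all subgroups is the method of Eskin, Margulis and Mozes \cite[Section 5]{EMM}. We use it in a form close to \cite{BQ} and \cite{KKLM}. For one form, an estimate of the following kind is proved in \cite{BGHM}.

\begin{prop}\label{moment}
For every $\varepsilon>0$,
$$\int_{[0,1]^r}H(\Lambda_{P,\alpha})^{2\theta}\,d\alpha\ll_\varepsilon P^{\kappa+\varepsilon}.$$
\end{prop}

\begin{proof}
Fix $P_0\geq2$. Let $\Omega\geq1$ bound the operator norms of $a_{P_0}s_\alpha$ and of its inverse on all exterior powers, for all $\alpha\in[0,1]^r$. Choose $0<\tau<\Omega^{-2}$. For $\Gamma$ of rank $j$ put $\phi(\Gamma)=\tau^{j(2n-j)}|\Gamma|^{-1}$. For a lattice $\Lambda$ of covolume $1$ let $\Phi(\Lambda)$ be the maximum of $\phi$ over its primitive subgroups. Then $\tau^{n^2}H\leq\Phi\leq H$.

Call a primitive subgroup $\Gamma\subseteq\Lambda$ large if $\phi(\Gamma)\geq\Omega^{-2}\Phi(\Lambda)$. There is at most one large subgroup of each rank $j$. Indeed, suppose that $\Gamma\neq\Gamma'$ are two of them. The groups $\Gamma\cap\Gamma'$ and $\Gamma''$ of (L3) have ranks $j-i$ and $j+i$ for some $i\geq1$. Then
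$$\Phi(\Lambda)^2\geq\phi(\Gamma\cap\Gamma')\phi(\Gamma'')\geq\tau^{-2i^2}\phi(\Gamma)\phi(\Gamma')\geq\tau^{-2}\Omega^{-4}\Phi(\Lambda)^2,$$
contrary to the choice of $\tau$.

For $\alpha\in[0,1]^r$, the maximum defining $\Phi(a_{P_0}s_\alpha\Lambda)$ is attained at the image of a large subgroup of $\Lambda$, by the definition of $\Omega$. We sum Lemma \ref{onestep} over the at most $2n+1$ large subgroups and obtain
\begin{equation}\label{contract}
\int_{[0,1]^r}\Phi(a_{P_0}s_\alpha\Lambda)^{2\theta}\,d\alpha\leq CP_0^\kappa\,\Phi(\Lambda)^{2\theta},
\end{equation}
where $C$ is independent of $P_0$, $\tau$ and $\Lambda$. We choose $P_0$ so that $C\leq P_0^\varepsilon$. By \eqref{commute},
$$a_{P_0}s_{\beta_l}\cdots a_{P_0}s_{\beta_1}=a_{P_0^l}\,s_\alpha,\qquad\alpha=\beta_1+P_0^{-2}\beta_2+\dots+P_0^{-2(l-1)}\beta_l.$$
If $\beta_1,\dots,\beta_l$ are independent and uniformly distributed in $[0,1]^r$, then $\alpha$ is uniformly distributed modulo $\Z^r$. So $l$ applications of \eqref{contract} prove the claim for $P=P_0^l$. For $P_0^l\leq P<P_0^{l+1}$ we have $H(\Lambda_{P,\alpha})\ll_{P_0}H(\Lambda_{P_0^l,\alpha})$, and the general case follows.
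\end{proof}

Write $e(t)=\exp(2\pi it)$. Fix a smooth function $w\geq0$ on $\R^n$ with compact support, on which constants may now depend. For $\alpha,\gamma\in\R^r$, $c\in\Z^r$ and $m\geq1$ put
\begin{gather*}
S(\alpha)=\sum_{x\in\Z^n}w(x/P)\,e(q_\alpha(x)),\qquad I(\gamma)=\int_{\R^n}w(x)\,e(q_\gamma(x))\,dx,\\
G(c/m)=m^{-n}\sum_{x\bmod m}e(q_c(x)/m).
\end{gather*}
Points $c/m$ of $\Q^r/\Z^r$ are always written with $\gcd(c_1,\dots,c_r,m)=1$. Put $\eta=1/(2r+4)$ and $\delta=\eta/(n+1)$. The major arcs $\mathfrak M\subset\R^r/\Z^r$ are the union of the boxes
$$\|\alpha-c/m\|_\infty\leq P^{-2+\eta},\qquad m\leq P^\eta.$$
These boxes are disjoint for large $P$. Since the $M_i$ are linearly independent integer matrices, there is an integer $m_0\geq1$ such that each $m_0\alpha_i$ is a fixed integer linear combination of the entries of $M_\alpha$.

\begin{lem}\label{weyl}
We have $|S(\alpha)|^2\ll P^nH(\Lambda_{P,\alpha})$. If $P$ is large and $\alpha\notin\mathfrak M$, then $H(\Lambda_{P,\alpha})\leq P^{n-\delta}$.
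\end{lem}

\begin{proof}
Expanding the square gives
$$|S(\alpha)|^2\leq\sum_{x\in\Z^n}\Bigl|\sum_{x'\in\Z^n}w\bigl((x'+x)/P\bigr)\,w(x'/P)\,e(x'^TM_\alpha x)\Bigr|.$$
The inner sum vanishes unless $\|x\|\ll P$. By Poisson summation it is
$$\ll P^n\sum_{y\in\Z^n}(1+P\|y+M_\alpha x\|)^{-2n-1}.$$
Thus $|S(\alpha)|^2\ll P^n\sum_{z\in\Lambda_{P,\alpha}}(1+\|z\|)^{-2n-1}$, and (L2) gives the first claim.

Now let $\alpha\in[0,1]^r$ and suppose that $H(\Lambda_{P,\alpha})>P^{n-\delta}$. The successive minima of $\Lambda_{P,\alpha}$ satisfy $P^{-1}\leq\lambda_i\ll P$. By (L1), $H_j\ll P^{\min(j,2n-j)}$, so $H=H_n$ for large $P$. Then (L1) gives $\lambda_n\ll P^{-1+\delta}$. Hence there are linearly independent vectors $(x_i,y_i)\in\Z^{2n}$, $1\leq i\leq n$, with
$$\|x_i\|\ll P^\delta,\qquad\|y_i+M_\alpha x_i\|\ll P^{-2+\delta}.$$
If the $x_i$ were dependent, Cramer's rule would give a nontrivial relation $\sum b_ix_i=0$ with integers $b_i\ll P^{n\delta}$. The integer vector $\sum b_iy_i$ would have length $O(P^{-2+\eta})$ and so would vanish too, which is impossible. Therefore $D=|\det(x_1,\dots,x_n)|$ satisfies $1\leq D\ll P^{n\delta}$. Multiplying by the adjugate of the matrix $(x_1,\dots,x_n)$, we see that $DM_\alpha$ is within $O(P^{-2+n\delta})$ of an integer matrix. So $m_0D\alpha$ is within $O(P^{-2+n\delta})$ of $\Z^r$. Since $n\delta<\eta$, we get $\alpha\in\mathfrak M$ for large $P$.
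\end{proof}

\begin{lem}\label{singular}
Assume $\theta<\frac14$. Then
$$\mathfrak S=\sum_{c/m\in\Q^r/\Z^r}G(c/m)\qquad\text{and}\qquad\mathfrak J=\int_{\R^r}I(\gamma)\,d\gamma$$
converge absolutely. If the system has a nonsingular zero over every $\Q_p$, then $\mathfrak S>0$. If $w$ is positive at a nonsingular real zero, then $\mathfrak J>0$.
\end{lem}

\begin{proof}
Let $\nu=\nu(c/m)$ be the index in $\Z^n$ of the group of those $x$ with $M_{c/m}x\in\Z^n$. Expanding the square gives $|G(c/m)|^2\leq1/\nu$. The matrix $\nu M_{c/m}$ is integral, so $m$ divides $m_0\nu$, and $\nu\gg m$.

The vectors $(x,-M_{c/m}x)$, with $x$ in the group above, form a subgroup $\Gamma\subset\Z^{2n}$. If $\|\alpha-c/m\|_\infty\leq P^{-2}$, then $|a_Ps_\alpha\Gamma|\ll\nu P^{-n}$, so $H(\Lambda_{P,\alpha})\gg P^n/\nu$. For $m\leq P/2$ these boxes are disjoint. Integrating over them and using Proposition \ref{moment}, we find
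$$\sum_{m\leq P/2}\ \sum_c\nu(c/m)^{-2\theta}\ll_\varepsilon P^\varepsilon.$$
Hence the terms with $P/4<m\leq P/2$ contribute $O(P^{2\theta-1/2+\varepsilon})$ to $\sum|G(c/m)|$. Summing over dyadic ranges shows that $\mathfrak S$ converges absolutely. By the Chinese remainder theorem, $\mathfrak S$ is then the absolutely convergent product over all primes $p$ of
$$\lim_{l\to\infty}p^{-l(n-r)}\,\#\{x\bmod p^l:q_1(x)\equiv\dots\equiv q_r(x)\equiv0\bmod p^l\}.$$
By Hensel's lemma, this limit is positive when there is a nonsingular zero over $\Q_p$.

For the integral, expanding the square and integrating by parts gives
$$|I(\gamma)|^2\ll\int_{\R^n}(1+\|x\|^2+\|M_\gamma x\|^2)^{-n}\,dx\ll\det(I_n+M_\gamma^2)^{-1/2}.$$
For $\Gamma=\Z^n\oplus0$ we have $|a_Ps_\alpha\Gamma|=P^{-n}\det(I_n+P^4M_\alpha^2)^{1/2}$. Apply Lemma \ref{onestep}, substitute $\gamma=P^2\alpha$ and let $P\to\infty$. This shows that $\det(I_n+M_\gamma^2)^{-\theta}$ is integrable over $\R^r$. As $\theta<\frac14$, the function $I$ is integrable too. It is the Fourier transform of the image of the measure $w(x)\,dx$ under $(q_1,\dots,q_r)$. So this image has a continuous density, whose value at $0$ is $\mathfrak J$. If $w$ is positive at a nonsingular zero, the implicit function theorem bounds this density from below by a positive number near $0$.
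\end{proof}

\begin{thm}\label{asymptotic}
Assume $\theta<\frac14$. Then, as $P\to\infty$,
$$\sum_{\substack{x\in\Z^n\\q_1(x)=\dots=q_r(x)=0}}w(x/P)=(\mathfrak S\mathfrak J+o(1))\,P^{n-2r}.$$
\end{thm}

\begin{proof}
The left side is the integral of $S(\alpha)$ over $\R^r/\Z^r$. By Lemma \ref{weyl} and Proposition \ref{moment}, the complement of $\mathfrak M$ contributes
$$\ll P^{n/2}P^{(n-\delta)(1/2-2\theta)}\int_{[0,1]^r}H(\Lambda_{P,\alpha})^{2\theta}\,d\alpha\ll P^{n-2r-\delta(1/2-2\theta)+\varepsilon}.$$
This is $o(P^{n-2r})$ for small $\varepsilon$.

Let $\alpha=c/m+\beta$ lie in the box around $c/m$. Split $S(\alpha)$ into residue classes modulo $m$. Each class gives a Riemann sum of mesh $m/P$ for a function with Lipschitz constant $O(P^\eta)$. Hence
$$S(\alpha)=P^nG(c/m)I(P^2\beta)+O(P^{n-1+2\eta}).$$
The set $\mathfrak M$ has measure $O(P^{-2r+(2r+1)\eta})$, so
$$\int_{\mathfrak M}S(\alpha)\,d\alpha=P^{n-2r}\sum_{m\leq P^\eta}\sum_cG(c/m)\int_{\|\gamma\|_\infty\leq P^\eta}I(\gamma)\,d\gamma+O(P^{n-2r-\eta}).$$
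Lemma \ref{singular} finishes the proof.
\end{proof}

\begin{cor}\label{hasse}
Let $k$ be a number field and let $\theta<\frac14$. Consider a system over $k$ which is $\theta$-stable over $\C$ for every embedding $k\to\C$. If it has a nonsingular zero over every completion of $k$, then it has a zero over $k$.
\end{cor}

\begin{proof}
Express the variables and the equations in a $\Q$-basis of $k$, and clear denominators. This gives a system with integer coefficients, of $r'=r[k:\Q]$ forms in $n'=n[k:\Q]$ variables. Over $\C$, after linear changes of the variables and of the equations, it is the union of the conjugates of the given system, in disjoint sets of variables. By Lemma \ref{sum} it is $\theta$-stable over $\C$, and hence over $\R$. In particular $n'\geq r'/\theta>4r'$.

It has a nonsingular zero over each completion $\Q_v$, because $k\otimes\Q_v$ is the product of the completions of $k$ above $v$. Choose $w$ positive at a nonsingular real zero. By Lemma \ref{singular}, the sum in Theorem \ref{asymptotic} tends to infinity, so it has a term with $x\neq0$.
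\end{proof}

Together with Example \ref{smooth}, this answers Question \ref{QHasse}:

\begin{cor}\label{smoothhasse}
Let $X\subset\mathbb P^{n-1}$ be a smooth complete intersection of $r$ quadrics over a number field $k$, with $n\geq4r+1$. If $X$ has a point over every completion of $k$, then $X(k)\neq\emptyset$. For $k=\Q$, the asymptotic formula of Theorem \ref{asymptotic} holds for $X$.
\end{cor}

\begin{thm}\label{global}
Let $k$ be a totally imaginary number field all of whose residue fields have at least $Q_0(4r+1)$ elements. Then any $r$ quadratic forms over $k$ in more than $4r$ variables have a common zero over $k$.
\end{thm}

\begin{proof}
We may assume that there are exactly $4r+1$ variables. Suppose there is no common zero. Lemma \ref{minimal} gives a system in at most $4r+1$ variables which has no zero over $k$ and satisfies \eqref{subspace} with $\theta<\frac14$. By Proposition \ref{stable} it is $\theta$-stable over every completion of $k$, and under every complex embedding. By Proposition \ref{local} it has a nonsingular zero at every finite place. By the Nullstellensatz it then has one over $\overline k$, and hence at the infinite places, which are all complex. This contradicts Corollary \ref{hasse}.
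\end{proof}

\begin{rem}
The bound $4r$ cannot be lowered. The norm form of a quaternion division algebra over $k$, written in $r$ disjoint sets of variables, gives $r$ forms in $4r$ variables with no common zero.
\end{rem}

\section{Linked Pfister Forms and the $u$-Invariant}\label{SectionLink}

In this section we build the tower, force isotropy at the top of it, and descend.

\begin{lem}\label{tower}
Every number field $k$ admits a tower $k=k_0\subseteq k_1\subseteq\cdots$ of finite extensions of odd degree such that all residue fields of $k_i$ have at least $i+2$ elements.
\end{lem}

\begin{proof}
Suppose that $k_i$ has been constructed. Only finitely many of its primes have norm $i+2$. If there are none, put $k_{i+1}=k_i$. Otherwise use the Chinese remainder theorem to choose a monic cubic polynomial over the ring of integers of $k_i$ which is irreducible modulo each of them, and adjoin a root. These primes are inert in the resulting field $k_{i+1}$, so their norms increase.
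\end{proof}

The next proof is the Tsen--Lang argument, as adapted to extensions of odd degree by Leep \cite{Leep:2013}.

\begin{prop}\label{systems}
Let $F$ be finitely generated of transcendence degree $d$ over a totally imaginary number field $k$. Then any $r$ quadratic forms over $F$ in $n>2^{d+2}r$ variables have a common zero over an extension of $F$ of odd degree.
\end{prop}

\begin{proof}
Replace $k$ by its algebraic closure in $F$, which is again a totally imaginary number field. For the tower of Lemma \ref{tower}, each $F_i=F\otimes_kk_i$ is then a field, of odd degree over $F$.

Choose a transcendence basis $t_1,\dots,t_d$ of $F/k$ and a basis $b_1,\dots,b_D$ of $F$ over $k(t_1,\dots,t_d)$. Let $A_N$ be the $k$-span of the elements $b_jt_1^{m_1}\cdots t_d^{m_d}$ with $0\leq m_1,\dots,m_d<N$. It has dimension $DN^d$. Expand in the basis $b_1,\dots,b_D$ all products $ab_jb_l$, where $a$ is a coefficient of one of the given forms $q_1,\dots,q_r$. Let $c\in k[t_1,\dots,t_d]$ be a common denominator. Then there is an $N_0$, independent of $N$, such that each of $cq_1,\dots,cq_r$ maps $A_N^n$ into $A_{2N+N_0}$.

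The vanishing of $q_1,\dots,q_r$ on a vector of $A_N^n$ thus amounts to the vanishing of $rD(2N+N_0)^d$ quadratic forms over $k$ in $nDN^d$ variables. Since $n>2^{d+2}r$, we can fix $N$ with
$$nDN^d>4rD(2N+N_0)^d.$$
By Theorem \ref{global}, these forms have a common zero over $k_i$ for large $i$. It gives a nonzero vector in $(A_N\otimes_kk_i)^n\subseteq F_i^n$ at which $q_1,\dots,q_r$ vanish.
\end{proof}

\begin{thm}\label{main}
Let $F$ be finitely generated of transcendence degree $d$ over a totally imaginary number field. Then $u(F)=2^{d+2}$.
\end{thm}

\begin{proof}
Proposition \ref{systems} with $r=1$ and (Q1) give $u(F)\leq2^{d+2}$. The opposite inequality is classical. Local parameters $\pi_1,\dots,\pi_d$ at a smooth closed point of a model of $F$ define a valuation of $F$ whose value group $\Z^d$ is freely generated by their values, and whose residue field is a number field. Lift an anisotropic diagonal form of dimension $4$ from the residue field to $F$. Its product with $\langle1,\pi_1\rangle\otimes\dots\otimes\langle1,\pi_d\rangle$ has anisotropic residue forms, so it is anisotropic.
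\end{proof}

\begin{cor}\label{nonreal}
Every nonreal finitely generated field $F$, of any characteristic, has finite $u$-invariant.
\end{cor}

\begin{proof}
In positive characteristic this is the Tsen--Lang theorem. Let $F$ have transcendence degree $d$ over $\Q$, and let $-1$ be a sum of $s$ squares in $F$. By Theorem \ref{main}, $u(F(\sqrt{-1}))=2^{d+2}$. Let $\varphi$ be anisotropic over $F$. Repeated use of (Q4) gives
$$\varphi\cong\varphi_0\perp2\times\varphi_1\perp4\times\varphi_2\perp\cdots$$
with each $\varphi_j$ anisotropic over $F(\sqrt{-1})$. If $2^j>s$, then $2^j\times\langle1\rangle$ is isotropic, so $\varphi_j$ has dimension $0$. Hence $\dim\varphi\leq(2s-1)2^{d+2}$.
\end{proof}

This settles Question \ref{Qu}. For Question \ref{Qlink} we add one common slot at a time, and we can treat three forms at once.

\begin{thm}\label{linkage}
Let $F$ be as in Theorem \ref{main}. Any three $(d+2)$-fold Pfister forms over $F$ are $(d+1)$-linked. In particular, every class in $H^{d+2}(F,\Z/2\Z)$ is a symbol.
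\end{thm}

\begin{proof}
Every $(d+1)$-fold Pfister form divides the hyperbolic $(d+2)$-fold Pfister form. So we may assume that the three forms $\varphi_1,\varphi_2,\varphi_3$, not necessarily distinct, are anisotropic. Suppose that they have a common $m$-fold factor $\rho$ with $0\leq m\leq d$, and write $\varphi_i\cong\rho\perp\varphi_i'$. The two forms
$$q_1=\varphi_1'(x_1)-\varphi_2'(x_2),\qquad q_2=\varphi_1'(x_1)-\varphi_3'(x_3)$$
are defined on a space of dimension $3(2^{d+2}-2^m)\geq9\cdot2^d$. By Theorem \ref{main} this exceeds $u(F(t))=8\cdot2^d$. So by (Q2) they have a common zero $(x_1,x_2,x_3)$ over $F$. The common value $a$ of the $\varphi_i'(x_i)$ is nonzero, because some $x_i$ is nonzero and the $\varphi_i'$ are anisotropic. By (Q3), $\rho\otimes\langle1,a\rangle$ is a common $(m+1)$-fold factor. Induction from $\rho=\langle1\rangle$ proves the first claim.

It follows that a sum of two symbols in $H^{d+2}(F,\Z/2\Z)$ is a symbol. The symbols generate this group by \cite{Voevodsky}.
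\end{proof}

\begin{cor}\label{brauer}
Let $F$ be as in Theorem \ref{main}. Every central simple $F$-algebra of exponent $2$ is Brauer equivalent to a tensor product of at most $2^{d+1}-1$ quaternion algebras.
\end{cor}

\begin{proof}
By Merkurjev's theorem (see \cite[Chapter VIII]{EKM}), the class of the algebra is the Clifford invariant of an anisotropic form of trivial discriminant and even dimension $2l$. Such an invariant is a sum of $l-1$ quaternion classes, and $2l\leq2^{d+2}$.
\end{proof}

\begin{exmpl}
Every quadratic form in $9$ variables over $\Q(\sqrt{-1})(x)$ is isotropic, and so is every form in $17$ variables over $\Q(\sqrt{-1})(x,y)$. Over the second field, any three $4$-fold Pfister forms have a common $3$-fold factor.
\end{exmpl}

For nonreal fields that contain no totally imaginary number field, such as the function field of the conic $x^2+y^2=-1$ over $\Q$, Corollary \ref{nonreal} gives only an upper bound. The obstacle is that the system produced by Lemma \ref{minimal} need not have a real zero.

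\begin{ques}
Is $u(F)=2^{d+2}$ for every nonreal field $F$ which is finitely generated of transcendence degree $d$ over $\Q$?
\end{ques}

\end{document}
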